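\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\cD}{\mathcal D}
\newcommand{\fg}{\mathfrak g}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Epi}{Epi}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\renewcommand{\labelenumi}{(\roman{enumi})}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
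\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Covers of Lie Type of an Arbitrary Curve in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be any smooth projective curve of genus $g\geq 2$ in characteristic
$p$, and $G$ a simply connected almost simple group. For $p$ large in terms
of $g$ and $G$, and for every power $q=p^\nu$, we give an asymptotic formula
for the number of \'etale covers of $X$ with group $G(\FF_q)$ or one of its
twisted forms. The leading term is $\delta^\nu q^d$, where $d$ is the dimension
of the moduli space of $G$-bundles and $\delta$ is the degree of its
generalized Verschiebung. It does not depend on $X$. In particular, for $p$
large, every finite simple group of Lie type of bounded rank in characteristic
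$p$ is a quotient of the fundamental group of every curve of genus $g$. The
proof combines a bound on how far Frobenius can destabilize a family of bundles
with a fixed point estimate which is uniform in the degree of the map.
\end{abstract}
\maketitle

\section{Introduction}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$, and
$X$ is a smooth connected projective curve of genus $g\geq2$ over $k$. We are
concerned with the following form of the Riemann existence problem.

\begin{ques}\label{ques}
Given a finite group $\Gamma$, how many connected \'etale $\Gamma$-covers does
$X$ have? In particular, does it have any?
\end{ques}

Over the complex numbers the answer depends only on $g$ and $\Gamma$. By
Grothendieck's specialization theorem \cite{sga1}, it is unchanged in
characteristic $p$ if $p\nmid|\Gamma|$. Otherwise the complex count is only an
upper bound, and the true answer can depend on $X$, as it already does for
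$\Gamma=\ZZ/p\ZZ$. The finite quotients of $\pi_1(X)$ are not known; see the
survey \cite{hops}.

Osserman's count of rational functions with prescribed ramification \cite{os1}
was made with two applications in view: the existence of tame covers in
characteristic $p$ \cite{os3}, and the geometry of the generalized Verschiebung
\cite{os2}. His method is degeneration, and it gives information about general
curves. We show that the existence problem and the Verschiebung are tied together
by a formula which holds for every curve.

\begin{notn}
Let $G$ be a split, simply connected, almost simple group over $\ZZ$, with
center $Z$ and Lie algebra $\fg$. Put
$$r=\dim G,\qquad d=(g-1)r.$$
For $q=p^\nu$ with $\nu\geq1$, and a diagram automorphism $\sigma$ (possibly
trivial), let $\tau:G\to G$ be the composite of $\sigma$ with the $q$-power
Frobenius, and put $\Gamma=G^\tau$. Examples are $\SL_n(\FF_q)$,
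$\mathrm{SU}_n(\FF_q)$ and $E_8(\FF_q)$. Unless we say otherwise, implied
constants, and the meaning of ``$p$ large'', depend only on $g$ and $G$.
\end{notn}

\begin{defn}
Let $M$ be the moduli space of semistable $G$-bundles on $X$; it has dimension
$d$. The {\bf generalized Verschiebung} is the rational map
$V:M^{(p)}\dashrightarrow M$ given by pullback under the relative Frobenius
$F:X\to X^{(p)}$.
\end{defn}

\begin{thm}\label{main}
There are constants $p_0$ and $c>0$, depending only on $g$ and $G$, such that
the following hold for $p\geq p_0$.
\begin{enumerate}
\item The map $V$ is dominant. Its degree $\delta$ is the same for all curves of
genus $g$ in characteristic $p$, and $cp^d\leq\delta\leq p^d$.
\item For every curve $X$, every $q=p^\nu$ and every $\sigma$,
\begin{equation}\label{formula}
\frac{|\Epi(\pi_1(X),\Gamma)|}{|\Gamma|}=\delta^\nu q^d+O(q^{2d-1}).
\end{equation}
\end{enumerate}
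\end{thm}

\begin{cor}\label{exist}
Given $g\geq 2$ and $R\geq1$, there is a $p_1$ with the following property. If
$p\geq p_1$, then every finite simple group of Lie type in characteristic $p$,
with root system of rank at most $R$, is the Galois group of a connected \'etale
cover of every curve of genus $g$ in characteristic $p$.
\end{cor}

\begin{rem}
The main term in \eqref{formula} is at least $c^\nu q^{2d}$, so the relative
error is $O((cp)^{-\nu})$. This is small for all $q$, including $q=p$. The
corresponding count in characteristic $0$ is $q^{2d}+O(q^{2d-1})$. Thus
$(\delta/p^d)^\nu$ is, asymptotically, the probability that a $\Gamma$-cover
has good reduction (Corollary \ref{good}). We do not compute $p_0$, and we prove
nothing about the smaller primes.
\end{rem}

For the \emph{general} curve, the existence statement in Corollary \ref{exist}
follows from Stevenson's theorem \cite{st} that every group with $g$ generators
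occurs. For an arbitrary curve, the closest earlier result is that of Ducrohet
and Mehta \cite{dm}. They use Hrushovski's theorem \cite{hr} to show that
Frobenius-periodic vector bundles are dense in moduli. By Lange and Stuhler
\cite{ls}, such bundles come from representations over finite fields, but the
argument does not prescribe the field or count the representations. Li and Tian
\cite{lt} count periodic bundles in genus $1$. In genus at least $2$ we know of
no earlier asymptotic count, nor of a proof that $\mathrm{PSL}_2(\FF_p)$, say,
occurs for every curve.

For $G=\SL_n$, dominance of $V$ is \cite[Thm.~A.6]{os2}. For $G=\SL_2$ and a
general curve, $\delta$ was computed in genus $2$ by Osserman \cite{os2} and
Lange and Pauly \cite{lp}, and in all genera by Kondo and Wakabayashi \cite{kw}
and Zhang \cite{zh}. Pham and Pauly \cite{pp} study the rank $2$ degree through
connections on a very stable bundle, and very stable bundles are central here as
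well.

Our method is to count fixed points of the iterates of Frobenius pullback on $M$.
There are two obstacles. First, Frobenius can destabilize a bundle, and the
resulting base locus of $V$ could make $\delta$ small. We bound the loss along
any curve in $M^{(p)}$ by the contact of its image with the locus of bundles
carrying a nilpotent Higgs field. The bound is independent of $p$. Second, the
map to be counted has degree growing with $q$, whereas the constants in the
twisted Lang--Weil estimates of \cite{hr} and \cite{sv} depend on the
correspondence. We prove an estimate with sufficiently good dependence on the
degree by deforming the identity map of $M$ to a constant map, in the spirit of
the Bloch--Srinivas decomposition of the diagonal.

Section \ref{s-translate} translates Question \ref{ques} into a count of periodic
bundles, and Section \ref{s-generate} disposes of the homomorphisms which are not
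surjective. Section \ref{s-unstable} analyzes specialization to unstable bundles,
and Section \ref{s-degree} deduces Theorem \ref{main}(i). Section \ref{s-deform}
proves the fixed point estimate and Theorem \ref{main}(ii). Section
\ref{s-further} contains examples and questions. Appendix \ref{s-moduli} verifies
that the standard properties of $M$ hold uniformly in large characteristic.

\section{Translation to Periodic Bundles}\label{s-translate}

We begin by collecting what we need about $M$. Let $S$ be the scheme of
tricanonically embedded smooth curves of genus $g$. It is smooth and of finite
type over $\ZZ$, with geometrically irreducible fibers \cite{dmu}. The stack
$\Bun_G$ of $G$-bundles on the universal curve is smooth over $S$, with
geometrically irreducible fibers \cite{ds}. Let
$\cU^\circ\subset\cU\subset\Bun_G$ be the open substacks on which the vector bundle
$\ad E$ is stable and semistable, respectively. They are of finite type.

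Let $\Theta$ be the line bundle $\det R\Gamma(\ad E)^{-1}$ on $\Bun_G$. Since
$\det(\ad E)$ is trivial, for any vector bundle $H$ on a fixed curve we have
\begin{equation}\label{twist}
\det R\Gamma(\ad E\otimes H)^{-1}\cong\Theta^{\operatorname{rk}H}.
\end{equation}
To see this, filter $H$ by line bundles, and then add or remove points.

\begin{defn}\label{unirat}
A variety $M\subset\PP^n$ of dimension $d$ is {\bf $\ell$-unirational} if there
are polynomials $u_0,\dots,u_n$ on $\Aff^d$ and a form $z$ on $\PP^n$, all of
degree at most $\ell$, such that $M_z=M\cap\{z\neq0\}$ is non-empty and
$u=(u_0:\dots:u_n)$ is a finite \'etale map from
$A=\{a\in\Aff^d:z(u(a))\neq0\}$ onto $M_z$. We require $z$ to have positive degree.
\end{defn}

\begin{prop}\label{moduli}
After inverting finitely many primes, there are integers $n,N,\ell$, a flat
projective $S$-scheme $\cM$, a morphism $\pi:\cU\to\cM$, an open subscheme
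$\cM^\circ$ and a closed subscheme $\cW$ of $\cM$ with the following properties.
Roman letters denote geometric fibers over $S$.
\begin{enumerate}
\item $M$ is a normal variety of dimension $d$, with a projectively normal
embedding in $\PP^n$ compatible with base change. We have $\pi_*\cO_U=\cO_M$ and
$\pi^*\cO(1)\cong\Theta^N$.
\item $\pi^{-1}(\cM^\circ)=\cU^\circ$, the map $\cU^\circ\to\cM^\circ$ is a gerbe
banded by $Z$, and $M^\circ$ is smooth and non-empty.
\item Every $k((t))$-point of $U^\circ$ extends, after a finite field extension, to
a point of $U$ over the valuation ring.
\item $W$ contains $M\setminus M^\circ$, and some form $w$ of degree $\ell$ vanishes
on the scheme $W$ but not on $M$. Moreover, let $B$ be an Artin local ring, let
$E\in\cU(B)$, and let $\theta\in H^0(\ad E\otimes\omega)$ be non-zero modulo the
maximal ideal. If $\det(T-\ad\theta)=T^r$, then $\pi(E)\in\cW(B)$.
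\item $M$ is $\ell$-unirational.
\end{enumerate}
\end{prop}

The proof is in Appendix \ref{s-moduli}. From now on $p$ is large. Write $F_X$ for
the absolute Frobenius of $X$. Extension of structure group along $\tau$ is given by
$\tau_*E=\sigma_*(F_X^\nu)^*E$. The following is the correspondence of \cite{ls} in
the form we need.

\begin{prop}\label{lang}
The number of homomorphisms $\pi_1(X)\to\Gamma$ which act irreducibly on $\fg_k$,
divided by $|\Gamma|$, is the number of isomorphism classes of $E\in U^\circ(k)$ with
$\tau_*E\cong E$. For such an $E$, all the bundles $(F_X^j)^*E$ lie in $U$.
\end{prop}

\begin{proof}
By Lang's theorem, $h\mapsto h^{-1}\tau(h)$ is a $\Gamma$-torsor $G\to G$. Hence
$\Gamma$-torsors on $X$ are equivalent to pairs consisting of a $G$-bundle $E$ and an
isomorphism $\tau_*E\cong E$. For such a pair, $\ad E$ and its Frobenius pullbacks
become trivial on a finite \'etale Galois cover, so they are semistable. A subbundle
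of degree $0$ of a trivial bundle is constant. Thus $\ad E$ is stable exactly when the
monodromy acts irreducibly on $\fg_k$.

Count objects with weight $1/|\mathrm{Aut}|$. A conjugation-invariant set of
homomorphisms then contributes its cardinality divided by $|\Gamma|$. On the other
side, if $E\in U^\circ(k)$ and $\tau_*E\cong E$, then there are $|Z(k)|$ isomorphisms,
permuted by $\mathrm{Aut}(E)=Z(k)$. So $E$ contributes $1$.
\end{proof}

\section{Generation Results}\label{s-generate}

Let $\Pi$ be the fundamental group of a closed orientable surface of genus $g$.
Since $\pi_1(X)$ is a quotient of the profinite completion of $\Pi$ \cite{sga1}, we
may bound the unwanted homomorphisms by working with $\Pi$. The result of this
section is a version with a power saving of a theorem of Liebeck and Shalev \cite{lsh}.

We will use the following form of B\'ezout's theorem several times
\cite[\S12.3]{fu}. If $Y\subset\PP^n$ has pure dimension $e$, then its intersection
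with any collection of hypersurfaces of degree at most $m$ has at most
$m^e\deg Y$ isolated points.

We also use a theorem of Larsen and Pink \cite[Thm.~0.5]{lpk}, in the following form.
There is a family of proper closed subgroups of the adjoint group $G_{\ad}$, over a
base of finite type over $\ZZ$, such that any finite subgroup of $G_{\ad}(k)$ contained
in no member of the family lies between $G_{\ad}^{\tau'}$ and its derived group, for
some Frobenius map $\tau'$.

\begin{prop}\label{generate}
The number of homomorphisms $\Pi\to\Gamma$ which are not surjective, or which act
reducibly on $\fg_k$, is $O(q^{(2g-1)r-1})$.
\end{prop}

\begin{proof}
Call a geometric point of the $\ZZ$-scheme $\Hom(\Pi,G)$ \emph{special} if it acts
reducibly on $\fg$, or if its image in $G_{\ad}$ lies in a member of the Larsen--Pink
family. The special points form a constructible set.

Over $\mathbb C$, the scheme $\Hom(\Pi,G)$ is irreducible of dimension $(2g-1)r$
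\cite{li}, and it contains homomorphisms with Zariski dense image. So its generic point
acts irreducibly on $\fg$ and has infinite image. That image is therefore Zariski dense,
and the generic point is not special. It follows that for $p$ large the special points
lie in a closed subset of bounded degree and of dimension at most $(2g-1)r-1$. The fixed
points of $\tau$ are isolated solutions of equations of degree $O(q)$. By B\'ezout, there
are $O(q^{(2g-1)r-1})$ special homomorphisms to $\Gamma$.

Now let $\rho:\Pi\to\Gamma$ be neither special nor surjective, and let $\tau'$ be as in
the Larsen--Pink theorem. As $p\geq5$, the map $\tau'$ is conjugate to the composite of a
diagram automorphism $\sigma'$ with the $q'$-power Frobenius, for some $q'$. By
Steinberg's restriction theorem \cite{stb}, the $p^j$-power Frobenius twist of $\fg_k$ is
isomorphic to $\fg_k$ as a module for the derived group of $G_{\ad}^{\tau'}$ only if $p^j$
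is a power of $q'$. The $q$-power twist is isomorphic to $\fg_k$ as a $\Gamma$-module.
Hence $q$ is a power of $q'$.

If $q'=q$, then the image of $\rho$ in the simple group $\Gamma/Z(\Gamma)$ has bounded
index, so for $p$ large it is the whole group. Since $\Gamma$ is perfect, $\rho$ would be
surjective. Thus $q'\leq q^{1/2}$, and there are $O(\nu)$ possibilities for $(q',\sigma')$.

Fix one of them. There are $O(q'^{\,2gr})$ homomorphisms $\Pi\to G_{\ad}^{\tau'}$. Those
acting irreducibly on $\fg_k$ have trivial centralizer in $G_{\ad}(k)$, so they fall into
$O(q'^{\,(2g-1)r})$ conjugacy classes. For the same reason, each $G_{\ad}(k)$-conjugacy
class contains at most $|G_{\ad}^\tau|=O(q^r)$ homomorphisms to $G_{\ad}^\tau$. Each of
these has at most $|Z(k)|^{2g}$ lifts to $\Gamma$. The total is $O(\nu q^{(g+1/2)r})$. This
suffices, because
$$(2g-1)r-1-(g+\tfrac12)r=(g-\tfrac32)r-1\geq\tfrac12.\qedhere$$
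\end{proof}

\section{Specialization to Unstable Bundles}\label{s-unstable}

In a family of semistable bundles, the Frobenius pullback may be semistable generically
and unstable on the special fiber. We measure the instability by comparing the pullback
with a semistable model, as in Langton's theorem \cite{la}. The canonical connection has
a pole on the semistable model, and its polar part is a Higgs field. The first point is
that this Higgs field is nilpotent to the full order of the pole.

Let $R$ be a discrete valuation ring of characteristic $p$, with uniformizer $t$ and
fraction field $K$. For $y\in\cM(R)$, let $\ord_W(y)$ be the supremum of the $s$ such that
$y$ modulo $t^s$ lies in $\cW$. Suppose $E'\in\cU(R)$ is a bundle on a curve $X_R$, and
$\nabla$ is a connection on $E'_K$ relative to $K$. In \'etale local trivializations of
$E'$ write $\nabla=\mathrm d+\alpha$. The {\bf polar order} of $\nabla$ is the least
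$s\geq0$ such that all the forms $t^s\alpha$ are regular.

\begin{lem}\label{pole}
Suppose that $\ad E'_K$ extends to a vector bundle $\Lambda$ on $X_R$ on which $\nabla$ is
regular. Then the polar order $s$ of $\nabla$ on $E'$ satisfies $s\leq\ord_W(\pi(E'))$.
\end{lem}

\begin{proof}
We may assume $s>0$. A change of trivialization conjugates $\alpha$ and adds a regular form.
So the forms $t^s\alpha$ glue modulo $t^s$ to a section $\theta$ of $\ad E'\otimes\omega$ over
$R/t^s$. It is non-zero modulo $t$. By Proposition \ref{moduli}(iv), it suffices to show that
$\det(T-\ad\theta)=T^r$. This can be checked at the generic point $\eta$ of the special fiber.

The local ring at $\eta$ is a discrete valuation ring with uniformizer $t$. Choose a basis
$e_1,\dots,e_r$ of $(\ad E')_\eta$, and integers $a_j$, such that the $t^{a_j}e_j$ form a basis
of $\Lambda_\eta$. Let $J$ be the matrix of $\nabla$ in the basis $e_j$, with respect to a
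generator of $\omega_\eta$. Then $t^sJ$ represents $\ad\theta$ modulo $t^s$. Since $\nabla$ is
$K$-linear, its matrix in the basis $t^{a_j}e_j$ is a conjugate of $J$, and this matrix is
integral. Hence the characteristic polynomial of $J$ is integral. All non-leading coefficients
of the characteristic polynomial of $t^sJ$ are therefore divisible by $t^s$.
\end{proof}

We now fix $X$, and take $R=k[[t]]$ and $X_R=X\times\Spec R$.

\begin{thm}\label{index}
Let $E\in U^{(p)}(R)$ and $E'\in U(R)$, and suppose given an isomorphism $F^*E_K\cong E'_K$.
Define $\beta\in\ZZ$ by the equality of lattices $\Theta(E')=t^\beta\,\Theta(F^*E)$. Then
$$0\leq\beta\leq2(g-1)r^3\ord_W(\pi(E')),$$
and $\beta=0$ if and only if $F^*E\in U(R)$.
\end{thm}

\begin{proof}
Put $\Lambda=\ad F^*E$ and $\Lambda'=\ad E'$, and write $\bar\Lambda,\bar\Lambda'$ for their
special fibers. For $i\in\ZZ$ set
$$\Lambda_i=\Lambda\cap t^i\Lambda',\qquad Q_i=\Lambda_i/\Lambda_{i+1},\qquad
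P^i=\Lambda_i/t\Lambda_{i-1}.$$
Then $\Lambda_i=\Lambda$ for $i\ll0$, and $\Lambda_i=t^i\Lambda'$ for $i\gg0$. The $Q_i$ form a
finite increasing filtration of $\bar\Lambda'$, by multiplication by $t^{-i}$. The $P^i$ form a
finite decreasing filtration of $\bar\Lambda$. Both filtrations have the graded pieces
$\Lambda_i/(\Lambda_{i+1}+t\Lambda_{i-1})$. Since the total degree is $0$, we get
$\deg Q_i=-\deg P^{i+1}$.

By \eqref{twist}, we may compute $\Theta$ after tensoring with a line bundle of degree $g-1$ on
$X$. The Euler characteristic of the twist of $Q_i$ is then $\deg Q_i$. So passing from
$\Lambda_i$ to $\Lambda_{i+1}$ multiplies the lattice $\det R\Gamma^{-1}$ by $t^{-\deg Q_i}$, and
passing from $\Lambda'$ to $t\Lambda'$ does not change it. Thus
\begin{equation}\label{beta}
\beta=-\sum_i\deg Q_i=\sum_i\deg P^i.
\end{equation}
As $\bar\Lambda'$ is semistable, $\deg Q_i\leq0$, and so $\beta\geq0$. If $\beta=0$, then all $Q_i$
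have degree $0$. The graded pieces are then semistable of degree $0$, and hence so is
$\bar\Lambda$. Conversely, if $\bar\Lambda$ is semistable, then $\deg P^i\leq0$ for all $i$, and
$\beta=0$.

For the upper bound, let $\nabla$ be the canonical connection on $F^*E$. By Cartier descent, a
$\nabla$-stable subbundle of $\bar\Lambda$ is the pullback of a subbundle of the special fiber of
$\ad E$. It therefore has degree at most $0$. In particular, no proper non-zero step $H$ of the
Harder--Narasimhan filtration of $\bar\Lambda$ is $\nabla$-stable. The linear map
$H\to(\bar\Lambda/H)\otimes\omega$ induced by $\nabla$ is thus non-zero, so consecutive slopes
differ by at most $2g-2$. It follows that every subsheaf of $\bar\Lambda$ has degree at most
$2(g-1)r^2$.

Let $s$ be the polar order of $\nabla$ on $E'$. Then
$\nabla\Lambda_i\subset\Lambda_{i-s}\otimes\omega$, so $\nabla P^i\subset P^{i-s}\otimes\omega$.
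If $P^i$ and $P^{i-s}$ have the same rank, their common saturation is $\nabla$-stable, and
$\deg P^i\leq0$. The rank of $P^i$ drops at most $r$ times, so the two ranks differ for at most
$rs$ values of $i$. By \eqref{beta}, $\beta\leq2(g-1)r^3s$. Now apply Lemma \ref{pole}.
\end{proof}

\section{The Degree of the Verschiebung}\label{s-degree}

In this section we work over $S\otimes\FF_p$. The pullbacks $\cU^{(p)}$ and $\cM^{(p)}$ under the
absolute Frobenius of the base parametrize bundles on the Frobenius twist of the universal curve.
Consider the bundles $E$ such that $F^*E$ lies in $\pi^{-1}(\cM\setminus\cW)$. For these $\ad F^*E$
is stable, and hence so is $\ad E$. They therefore form the preimage of an open subscheme $\cD$ of
$(\cM^\circ)^{(p)}$, and we have a morphism
$$V:\cD\longrightarrow\cM\setminus\cW.$$
The target is irreducible. Source and target are both smooth of relative dimension $d$ over the base.

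\begin{prop}\label{proper}
This morphism is proper and surjective.
\end{prop}

\begin{proof}
We use the valuative criterion. After extending the discrete valuation ring $R$, we are given a
bundle $E$ on $X_K^{(p)}$ and an extension $E'\in\cU(R)$ of $F^*E$ with $\ord_W(\pi(E'))=0$. Extend
$\ad E$ to any vector bundle on $X_R^{(p)}$, and let $\Lambda$ be its Frobenius pullback. By Lemma
\ref{pole}, the canonical connection of $F^*E$ is regular on $E'$. Its $p$-curvature vanishes, so by
Cartier descent $E'$ is the pullback of an extension of $E$. This extension is an $R$-point of $\cD$.

It remains to prove dominance. Let $X$ be an ordinary curve, and put
$B=F_*\cO_X/\cO_{X^{(p)}}$. Then $B$ has no cohomology. By Raynaud's theorem
\cite[Thm.~4.1.1]{ra}, neither does $B\otimes L$ for a general line bundle $L$ of degree $0$. Let $E$
be induced from a general degree $0$ bundle under a maximal torus. Then $\ad E$ is a sum of trivial
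line bundles and general line bundles of degree $0$, so $B\otimes\ad E$ has no cohomology. Hence
$$R\Gamma(X^{(p)},\ad E)\longrightarrow R\Gamma(X,\ad F^*E)$$
is an isomorphism. Frobenius pullback, as a morphism of stacks of bundles smooth over the base, is
therefore smooth at $E$. Its image contains a non-empty open substack of the irreducible stack
$\Bun_G$, and so $V$ is dominant.
\end{proof}

We now fix $X$. By the proposition, the fiber $D$ of $\cD$ is dense in $M^{(p)}$. Put
$c_1=2N(g-1)r^3$.

\begin{prop}\label{forms}
There are forms $v_0,\dots,v_n$ of degree $p$ with the following properties.
\begin{enumerate}
\item For $E\in U^{(p)}(k)$, the $v_i$ all vanish at $\pi(E)$ if $F^*E\notin U$. Otherwise they give
homogeneous coordinates for $\pi(F^*E)$.
\item Let $x\in M^{(p)}(k[[t]])$ have generic point in $D$, and let $y\in M(k[[t]])$ extend its image
under $V$. Then $\min_i\ord v_i(x)\leq c_1\ord_W(y)$.
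\end{enumerate}
\end{prop}

\begin{proof}
By the projection formula and \eqref{twist} with $H=F_*\cO_X$, Frobenius pullback carries $\Theta$ to
$\Theta^p$. The coordinates on $M$ thus pull back to sections $v_i$ of $\Theta^{pN}$, defined on the
dense open substack of $U^{(p)}$ where $F^*E\in U$.

Let $E\in U^{(p)}(k[[t]])$ have generic point over $D$. By Proposition \ref{moduli}(iii), after a finite
extension there is an $E'$ as in Theorem \ref{index}. The coordinates on $M$ generate $\Theta(E')^N$,
so over the extension
\begin{equation}\label{order}
\min_i\ord v_i(E)=N\beta.
\end{equation}
The stack $U^{(p)}$ is smooth and irreducible, so such an arc passes through each of its $k$-points.
Since $\beta\geq0$, the $v_i$ have no poles on $U^{(p)}$. By Proposition \ref{moduli}(i), they are given
by forms of degree $p$. Both assertions now follow from \eqref{order} and Theorem \ref{index}. For (ii),
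we first lift $x$ to $U^{(p)}$ after a finite extension, which multiplies both sides by the same integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Let $x$ be a morphism from a smooth connected projective curve to $M^{(p)}$ whose image meets $D$. Let
$y$ extend $V\circ x$. Degrees being taken with respect to $\cO(1)$, we have
\begin{equation}\label{height}
p\deg x=\deg y+\sum_P\min_i\ord_Pv_i(x).
\end{equation}
If $y$ is constant, then it misses $W$. Proposition \ref{forms}(ii) then shows that the sum vanishes, so
$x$ is constant. Thus the proper morphism $\cD\to\cM\setminus\cW$ is finite. Its source and target are
smooth of the same dimension, so it is flat. Since the target is connected, the degree $\delta$ does not
depend on $X$.

If $w(y)$ is not identically zero, then the sum in \eqref{height} is at most $c_1\ell\deg y$. Hence
\begin{equation}\label{expand}
\frac{p}{1+c_1\ell}\deg x\leq\deg y\leq p\deg x.
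\end{equation}
On the closure of the graph of $V$, let $H_1$ and $H_2$ be the pullbacks of $\cO(1)$ from $M^{(p)}$ and
$M$. Both are globally generated. For $0\leq j<d$, the class $H_1^jH_2^{d-1-j}$ is therefore represented
by an effective $1$-cycle with no component in any given proper closed subset. Applying \eqref{expand} to
the components gives
$$\frac{p}{1+c_1\ell}\,H_1^{j+1}H_2^{d-1-j}\leq H_1^jH_2^{d-j}\leq p\,H_1^{j+1}H_2^{d-1-j}.$$
Since $H_1^d=\deg M$ and $H_2^d=\delta\deg M$, the result follows with $c=(1+c_1\ell)^{-d}$.
\end{proof}

\section{The Deformation Argument}\label{s-deform}

The following estimate holds in every positive characteristic. Its point is the explicit dependence of
the error on $m$.

\begin{thm}\label{fixed}
Let $M\subset\PP^n$ be an $\ell$-unirational variety of dimension $d\geq1$ over $k$, and let $q>1$ be a
power of $p$. Let $f=(f_0:\dots:f_n)$ be a dominant rational self-map of $M$, where each $f_i$ is a form of
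degree $m\geq1$ in $x_0^q,\dots,x_n^q$. Let $\Fix(f)$ be the set of points of $M$ at which the $f_i$ do not
all vanish and which are fixed by $f$. Then
$$|\Fix(f)|=\deg f+O(m^dq^{d-1}).$$
A hypersurface of degree at most $\ell$ which does not contain $M$ contains $O((mq)^{d-1})$ points of
$\Fix(f)$. The implied constants depend only on $n$ and $\ell$.
\end{thm}

\begin{proof}
The differential of $f$ is zero. So the points of $\Fix(f)$ are isolated solutions on $M$ of the equations
$x_if_j=x_jf_i$, which have degree $mq+1$. As $\deg M\leq\ell^d$, the second assertion follows from
B\'ezout. Take $u,z,A$ as in Definition \ref{unirat}, and let $e$ be the degree of $u$. It now suffices to
count $\Fix(f)\cap M_z$.

\emph{Step 1: the deformation.} Let $\Sigma\subset A\times A$ be the scheme of pairs $(a,a')$ such that the
$f_i$ do not all vanish at $u(a)$, and $f(u(a))=u(a')$. The first projection is \'etale. The second is
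dominant on each component, of total degree $e\deg f$. Since $u$ is \'etale and $f$ has zero differential,
$\mathrm da'=0$ on $\Sigma$.

Choose $b\in A$ such that the second projection is finite and flat over a neighborhood of $b$. Define
$C\subset\Sigma\times\Aff^1$ by the $d$ equations
$$a'-b=\lambda(a-b),$$
where $\lambda$ is the coordinate on $\Aff^1$. Their differentials are the entries of
$\lambda\,\mathrm da+(a-b)\,\mathrm d\lambda$, up to sign. So $C$ is \'etale over the locus $\lambda\neq0$.
The fiber over $0$ is finite, of length $e\deg f$. Thus $C$ is a quasi-finite local complete intersection
over $\Aff^1$, hence flat, and it is a reduced curve. Its fiber over $1$ has $e\,|\Fix(f)\cap M_z|$ points.

Let $\bar C$ be the smooth projective model of $C$, possibly disconnected. Call a point of $\bar C$
\emph{missing} if it does not lie on the normalization of $C$. For $j=0,1$, let $L_j$ be the sum of
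$\ord_P(\lambda-j)$ over the missing points $P$ with $\lambda(P)=j$. Computing the degree of $\lambda$ in two
ways gives
\begin{equation}\label{conserve}
e\deg f+L_0=e\,|\Fix(f)\cap M_z|+L_1.
\end{equation}

\emph{Step 2: the degree of the curve.} Let $h$ be the degree of the pullback of $\cO(1)$ under
$a:\bar C\to\PP^d$. The coordinates $(a,\lambda)$ identify $C$ with an open subscheme of the zero scheme of
the polynomials
$$u_i(a')f_j(u(a))-u_j(a')f_i(u(a)),\qquad a'=b+\lambda(a-b).$$
These are sections of $\cO(2\ell mq,\ell)$ on $\PP^d\times\PP^1$. The components of the closure of $C$ are
components of the intersection of $d$ general linear combinations of them. By the refined B\'ezout theorem
\cite[\S\S12.2--12.3]{fu},
\begin{equation}\label{hbound}
h\leq d\ell(2\ell mq)^{d-1}.
\end{equation}

\emph{Step 3: the loss at $0$.} Let $\lambda(P)=0$. If $\ord_P\lambda$ exceeds the order of the pole of $a$
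at $P$, then $a'(P)=b$. Since $\Sigma$ is finite over a neighborhood of $b$, the point $P$ is not missing.
The pole orders of $a$ sum to at most $h$, so $L_0\leq h$.

\emph{Step 4: the loss at $1$.} Let $P$ be any point of $\bar C$, with local parameter $t$. Call a vector
over $k[[t]]$ primitive if it is non-zero modulo $t$. Let $\tilde a$ be the primitive multiple of $(1,a)$ by
a power of $t$, and let $\tilde u$ be the homogenization of $u$ in degree $\ell$. Define
$$\gamma_P=\min_i\ord\tilde u_i(\tilde a),\quad x=t^{-\gamma_P}\tilde u(\tilde a),\quad
\zeta_P=\ord z(x),\quad\beta_P=\min_i\ord f_i(x).$$
These orders are finite by the definition of $\Sigma$. The map $u\circ a:\bar C\to\PP^n$ has degree
$\ell h-\sum\gamma_P$, so
\begin{equation}\label{sums}
\sum_P\gamma_P\leq\ell h,\qquad\sum_P\zeta_P\leq\ell^2h,\qquad\sum_P\beta_P\leq mq\ell h.
\end{equation}
We claim that if $P$ is missing and $\lambda(P)=1$, then
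\begin{equation}\label{key}
\ord_P(\lambda-1)\leq\gamma_P+\zeta_P+\frac{\beta_P}{q-1}.
\end{equation}

Suppose not, and put $\mu=\ord_P(\lambda-1)-\gamma_P$. Then $\mu>\zeta_P$ and $q\mu-\beta_P>\mu$. Write
$y\sim x$ if the vector $y$ is congruent modulo $t^\mu$ to a unit multiple of $x$. Let $\tilde a'$ be the
multiple of $(1,a')$ by the same power of $t$ as before. Since $a'-a=(\lambda-1)(a-b)$, we have
$\tilde a'\equiv\tilde a$ modulo $\lambda-1$. Hence $t^{-\gamma_P}\tilde u(\tilde a')\sim x$. This primitive
vector represents $u(a')=f(u(a))$, and so
$$t^{-\beta_P}f(x)\sim x.$$

If $y\sim x$, then $f(y)$ is congruent to a unit multiple of $f(x)$ modulo $t^{q\mu}$, because the $f_i$
involve only $q$th powers. As $q\mu-\beta_P>\mu$, it follows that $t^{-\beta_P}f(y)\sim x$ as well. Starting
from $x$ and iterating $j$ times, we obtain a vector $y_j\sim x$ whose class in $\PP^n$ is defined over
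$k((t^{q^j}))$. Taking $q^j\geq\mu$, we conclude that $\bar x\sim x$, where $\bar x\in k^{n+1}$ is the
constant term of $x$.

Now $z(\bar x)\neq0$, since otherwise $\zeta_P\geq\mu$. Likewise $f(\bar x)\neq0$, since otherwise
$\beta_P\geq q\mu$. As $A\to M_z$ is finite, $a$ is regular at $P$ and $a(P)\in A$. Then $a'(P)=a(P)$, and
$(a(P),a(P),1)$ is a point of $C$. So $P$ is not missing, which proves \eqref{key}.

By \eqref{sums} and \eqref{key}, $L_1\leq(\ell+\ell^2+2m\ell)h$. The theorem follows from \eqref{conserve}
and \eqref{hbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(ii)]
Let $\Phi$ be the rational self-map of $M$ given by the forms $v_i(x_0^p,\dots,x_n^p)$. It has degree
$p^d\delta$. By Proposition \ref{forms}(i), these forms vanish at $\pi(E)$ if $F_X^*E\notin U$, and otherwise
give $\pi(F_X^*E)$. The operation $E\mapsto\sigma_*E$ preserves $\ad E$, and hence $U$ and $\Theta$, so it acts
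on $M$ by a linear automorphism.

Let $f=\sigma\circ\Phi^\nu$, with the forms obtained by composition. They have degree $q$ in
$x_0^q,\dots,x_n^q$, and $\deg f=\delta^\nu q^d$. Theorem \ref{fixed} with $m=q$ gives
$$|\Fix(f)|=\delta^\nu q^d+O(q^{2d-1}).$$
The fixed points outside $M^\circ$ lie on $\{w=0\}$, so there are $O(q^{2d-2})$ of them.

For $E\in U^\circ(k)$, the point $\pi(E)$ lies in $\Fix(f)$ exactly when $(F_X^j)^*E\in U$ for $j\leq\nu$ and
$\pi(\tau_*E)=\pi(E)$. By Propositions \ref{moduli}(ii) and \ref{lang}, this is equivalent to $\tau_*E\cong E$.
Proposition \ref{lang} then shows that $|\Gamma|\cdot|\Fix(f)\cap M^\circ|$ is the number of homomorphisms
$\pi_1(X)\to\Gamma$ acting irreducibly on $\fg_k$. By Proposition \ref{generate}, this differs from the number
of surjections by $O(q^{(2g-1)r-1})$. Dividing by $|\Gamma|$, which is comparable to $q^r$, gives
\eqref{formula}.
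\end{proof}

\begin{proof}[Proof of Corollary \ref{exist}]
For $p\geq5$, every finite simple group of Lie type in characteristic $p$ is of the form $\Gamma/Z(\Gamma)$,
and only finitely many $G$ have rank at most $R$. For each of them, the ratio of the error term to the main
term in \eqref{formula} is $O((cp)^{-\nu})$. For $p$ large this is less than $1$ for all $\nu\geq1$.
\end{proof}

\section{Examples and Further Questions}\label{s-further}

We first compare with characteristic $0$. Let $\tilde X$ be the geometric generic fiber of a lift of $X$ to
the Witt vectors of $k$. We say that a cover of $\tilde X$ has good reduction if its monodromy factors through
the specialization map $\pi_1(\tilde X)\to\pi_1(X)$.

\begin{cor}\label{good}
For $p$ large, the proportion of connected \'etale $\Gamma$-covers of $\tilde X$ having good reduction is
$(\delta/p^d)^\nu+O(1/q)$.
\end{cor}

\begin{proof}
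The Frobenius--Mednykh formula gives
$|\Hom(\Pi,\Gamma)|=|\Gamma|^{2g-1}\sum_\chi\chi(1)^{2-2g}$. If $G$ has rank $l$, then $\Gamma$ has $O(q^l)$
irreducible characters, and the non-trivial ones have degree at least a constant times $q^l$; see \cite{lsh}.
So the sum is $1+O(1/q)$. By Proposition \ref{generate},
$|\Epi(\Pi,\Gamma)|/|\Gamma|=q^{2d}+O(q^{2d-1})$. Now divide \eqref{formula} by this.
\end{proof}

\begin{ex}
Let $G=\SL_2$ and $g=2$. For a general curve, $\delta=(p^3+2p)/3$ by \cite{os2} and \cite{lp}. So for $p$
large and every curve of genus $2$,
$$\frac{|\Epi(\pi_1(X),\SL_2(\FF_q))|}{|\SL_2(\FF_q)|}=q^3\Bigl(\frac{p^3+2p}{3}\Bigr)^{\nu}+O(q^5).$$
In particular, a proportion $\frac13+O(1/p)$ of the $\SL_2(\FF_p)$-covers of $\tilde X$ have good reduction,
even when $X$ is supersingular. In higher genus, Theorem \ref{main}(i) extends the formulas of \cite{kw} and
\cite{zh} from general curves to all curves for $p$ large, which again makes \eqref{formula} explicit.
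\end{ex}

\begin{ex}
The formula has the expected analogue for the multiplicative group. There $d=g$, the Verschiebung of the
Jacobian has degree $p^g$, and there are $(q-1)^{2g}$ homomorphisms to $\FF_q^\times$. It has no analogue for
the additive group: there are $q^{\gamma}$ homomorphisms to $\FF_q$, where $\gamma$ is the $p$-rank of $X$.
\end{ex}

Several questions remain.

\begin{ques}
Does $\delta^\nu q^d$ give the leading term as $\nu\to\infty$ in every characteristic? The error term in
\eqref{formula} is of smaller order as soon as $\delta>p^{d-1}$.
\end{ques}

\begin{ques}
Is there a similar formula for tame covers of $\PP^1$ with prescribed local monodromy at arbitrary points?
Theorem \ref{fixed} is available for moduli of parabolic bundles, but our proof that $V$ is dominant does not
carry over.
\end{ques}

\begin{ques}
For fixed $X$, do all but finitely many finite simple groups occur as quotients of $\pi_1(X)$? Our method says
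nothing about alternating groups, or about groups of Lie type whose rank is large compared with $p$.
\end{ques}

\appendix

\section{Moduli Spaces in Large Characteristic}\label{s-moduli}

We prove Proposition \ref{moduli} by spreading out from characteristic $0$. We repeatedly use that a
constructible subset of $S$ which contains $S_\QQ$ contains the fibers over all but finitely many primes.

\emph{The moduli space.} In characteristic $0$, a $G$-bundle is semistable exactly when its adjoint bundle is.
By \cite{ram}, \cite{fa} and \cite{knr}, we may write $\cU_\QQ=[Y/\GL_m]$, with an affine morphism
$Y\to\cM_\QQ$ which is the quotient in the sense of invariant theory. The scheme $\cM_\QQ$ is flat and projective
over $S_\QQ$, with normal fibers of dimension $d$, and a power $\Theta^N$ descends to a relatively ample line
bundle. Replacing $N$ by a multiple, we obtain an embedding in a projective bundle over $S_\QQ$ which is
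projectively normal on every fiber.

If $\ad E$ is stable, then $E$ is a stable $G$-bundle. Its automorphisms act on $\ad E$ by scalars preserving
the bracket, so its automorphism group is $Z$. Such bundles exist on every complex curve: take a representation
of $\Pi$ with dense image in a maximal compact subgroup of $G(\mathbb C)$. This gives (ii) over $\QQ$.

All of these objects are of finite presentation, so they extend after inverting finitely many primes. So do the
properties just listed, except possibly that $\cM$ is the quotient of $Y$. By Seshadri's finite generation theorem
\cite{se}, the quotient of $Y$ by $\GL_m$ is of finite type over $\cM$. It maps isomorphically to $\cM$ over $\QQ$,
and hence also after inverting finitely many more primes. Consequently, after any base change, $Y\to\cM$ is surjective
and sends invariant closed sets to closed sets. Moreover, the quotient of a geometric fiber of $Y$ is finite over $M$
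\cite{se}, \cite{al}. It is birational to $M$ by (ii), and $M$ is normal, so it equals $M$. This proves (i) and (ii).

For (iii), extend the image of the given point to an arc $\Spec k[[t]]\to M$, and pull $Y$ back to the arc. The closure
of the generic fiber is invariant, so it meets the special fiber. It therefore has a point over the valuation ring of
a finite extension of $k((t))$. By (ii), after a further finite extension, the generic fiber of the corresponding bundle
is the given one.

\emph{The subscheme $\cW$.} By Serre duality, the Higgs fields on a family of bundles are the linear functionals on a
coherent sheaf, compatibly with base change. So the non-zero Higgs fields up to scalar form a projective scheme over
$\cU$. Let $\mathcal P$ be its closed subscheme defined by the homogeneous equations $\det(T-\ad\theta)=T^r$. Let $\cW$ be
the union of the scheme-theoretic image of $\mathcal P$ in $\cM$ and the reduced complement of $\cM^\circ$. The last
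assertion of (iv) holds by construction.

The image of $\mathcal P$ in $\cM$ is closed. In characteristic $0$ the global nilpotent cone is Lagrangian
\cite{fa}, \cite{gi}, so a general $G$-bundle has no non-zero nilpotent Higgs field. Hence the support of $W$ is a proper
subset of $M$ in characteristic $0$, and so also in large characteristic. For all large $\ell$, the twist by $\cO(\ell)$ of
the ideal of $\cW$ is generated by sections locally on $S$. On each fiber, one of these sections is non-zero and serves as
$w$. This proves (iv).

\emph{Unirationality.} In characteristic $0$, the variety $M$ is unirational \cite{knr}. Restricting a parametrization to a
general linear subspace gives a dominant, generically \'etale rational map $u:\Aff^d\dashrightarrow M$. Consider the closure
of its graph in $\PP^d\times M$. The points at infinity, the common zeros of the $u_i$, and the points where $u$ is not
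\'etale form a proper closed subset of it. A form $z$ vanishing on the image of this subset, but not on $M$, is as required
in Definition \ref{unirat}.

Apply this at the geometric generic point of an irreducible closed subset of $S_\QQ$. The data $u,z$ and their properties
spread out over a scheme of finite type over $S$. By noetherian induction, the images of finitely many such schemes cover
$S_\QQ$, and hence all fibers of large characteristic. The degrees of $u$ and $z$ are thus bounded, and (v) holds for $\ell$
large. \qed

\end{document}
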